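# Integral realization of the Baum–Connes assembly map by metrics of positive scalar curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Xie, Yu and Zeidler proved that, in high dimensions, relative higher indices of metrics of positive scalar curvature rationally exhaust the image of the Baum–Connes assembly map. We prove this integrally, for every countable group. This gives the surjectivity half of Stolz' conjecture for all groups with surjective assembly map. If the assembly map is bijective and $\underline E\Gamma$ has a cocompact model, then $KO_n(C_r^*\Gamma)$ is a direct summand of Stolz' concordance group for all large $n$. We also treat the higher rho-invariant and higher homotopy groups, and show that the integral statement fails in the dimension range of the rational theorem.

## 1. Introduction

Let $\Gamma$ be a countable group, and write psc for positive scalar curvature. Stolz' group $R_n(B\Gamma)$ is the bordism group of compact spin $n$-manifolds over $B\Gamma$ with a psc metric on the boundary. If $M$ is a closed connected spin psc manifold of dimension $n-1\ge5$ with $\pi_1M=\Gamma$, then $R_n(B\Gamma)$ is isomorphic to the group $P(M)$ of concordance classes of psc metrics on $M$ ([St1], [XYZ, §4]).

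We consider the relative higher index, the higher rho-invariant and the assembly map:
$$\alpha\colon R_n(B\Gamma)\to KO_n(C_r^*\Gamma),\qquad \rho\colon \mathrm{Pos}_{n-1}(B\Gamma)\to S^\Gamma_{n-1}(E\Gamma),$$
$$\mu\colon KO_n^\Gamma(\underline E\Gamma)\to KO_n(C_r^*\Gamma).$$
Let $\mathrm{Bt}$ be a simply connected closed spin $8$-manifold with $\hat A=1$. Passing to the colimit under multiplication by $\mathrm{Bt}$ gives maps $\alpha[\mathrm{Bt}^{-1}]$ and $\rho[\mathrm{Bt}^{-1}]$. Stolz conjectured that $\alpha[\mathrm{Bt}^{-1}]$ is an isomorphism; see [RS] and [WXY, Appendix A].

Xie, Yu and Zeidler introduced a bordism group $R\Omega_n^\Gamma=R\Omega_n^{\mathrm{spin},\Gamma}(\underline E\Gamma,E\Gamma)$. A cycle is a proper cocompact spin $\Gamma$-manifold $Z=W_-\cup W_+$, cut along an invariant hypersurface. The action on $W_-$ is free, and $W_+$ carries an invariant psc metric that is a product near its boundary. We suppress the reference maps, which exist and are unique up to homotopy. The Dirac class of $Z$ and the manifold $W_-/\Gamma$ define maps
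$$\kappa\colon R\Omega_n^\Gamma\to KO_n^\Gamma(\underline E\Gamma),\qquad \mathrm{res}\colon R\Omega_n^\Gamma\to R_n(B\Gamma).$$
By [XYZ, §2],
$$\alpha\circ\mathrm{res}=\mu\circ\kappa. \tag{1}$$

### Previous results

* The main theorem of [XYZ] says that for $n\geq4$ the image of $\kappa\otimes\mathbb C$ contains the part of $KO_n^\Gamma(\underline E\Gamma)\otimes\mathbb C$ of homological degree at most $n-3$. Hence $\alpha[\mathrm{Bt}^{-1}]$ is rationally onto if $\mu$ is, and $\rho[\mathrm{Bt}^{-1}]$ is rationally onto if $\mu$ is a rational isomorphism. This extends [BG], [WY] and [BZ].
* For *torsion-free* groups satisfying the Baum–Connes conjecture, $\alpha[\mathrm{Bt}^{-1}]$ is onto [RS]. Ebert and Randal-Williams [ERW, Theorem B] extended this to all homotopy groups of the Bott-stabilized space of psc metrics.
* The kernel of $KO_n(B\Gamma)\to KO_n^\Gamma(\underline E\Gamma)$ consists exactly of the classes stably represented by psc manifolds. One inclusion is due to Stolz [St2] and the other to Ma, Wang, Xie, Yu and Zhu [MWXYZ]. This is an integral result on the existence of psc metrics, rather than on the range of their secondary invariants.

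To my knowledge, [XYZ] is still the best general result on the range of $\alpha$ and $\rho$ for groups with torsion, and integral surjectivity was open even for general finite groups.

### New results

A *finite $\Gamma$-complex* is a proper $\Gamma$-CW complex with finitely many orbits of cells. It has *type $(d,b)$* if its dimension is at most $d$ and its stabilizers have order at most $b$. Every class in $KO_n^\Gamma(\underline E\Gamma)$ comes from a finite subcomplex.

**Theorem A.** *For all $d,b$ there is a number $n_0(d,b)$ with the following property. Let $\Gamma$ be any countable group, let $X\subset\underline E\Gamma$ be a finite subcomplex of type $(d,b)$, and let $n\ge n_0(d,b)$. Then the natural map $KO_n^\Gamma(X)\to KO_n^\Gamma(\underline E\Gamma)$ lifts through $\kappa$ to a homomorphism*
$$KO_n^\Gamma(X)\longrightarrow R\Omega_n^\Gamma .$$
*If $\Gamma$ has a torsion-free normal subgroup of finite index $m$, it suffices that $n\ge 2m(d+8)$.*

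No prime is inverted, and no form of the Baum–Connes conjecture is assumed.

**Corollary B.**

1. *For every countable $\Gamma$, the image of $\alpha[\mathrm{Bt}^{-1}]$ contains the image of $\mu$. So $\alpha[\mathrm{Bt}^{-1}]$ is onto if $\mu$ is.*
2. *The image of $\rho[\mathrm{Bt}^{-1}]$ contains the kernel of $S_{n-1}^\Gamma(E\Gamma)\to S_{n-1}^\Gamma(\underline E\Gamma)$. So $\rho[\mathrm{Bt}^{-1}]$ is onto if $\mu$ is an isomorphism.*
3. *If $\mu$ is an isomorphism and $\underline E\Gamma$ has a finite model, then $\alpha\colon R_n(B\Gamma)\to KO_n(C_r^*\Gamma)$ is split surjective for all large $n$. For finite $\Gamma$ this holds when $n\ge16|\Gamma|$.*

Part 3 applies to all hyperbolic and all crystallographic groups. As a finite example, let $M$ be a spin psc manifold of dimension $8k\ge16\,j!$ whose fundamental group is the symmetric group $S_j$. Then $P(M)$ has a direct summand $(\mathbb Z/2)^{p(j)}$, where $p(j)$ is the number of partitions of $j$. The rational theorem gives nothing in these dimensions.

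Let $\mathcal R^+(M)$ be the space of psc metrics on $M$.

**Corollary C.** *Suppose that $\mu$ is onto, that $\underline E\Gamma$ has a $d$-dimensional model, and that the finite subgroups of $\Gamma$ have order at most $b$. Let $k\geq1$. Let $M$ be a closed connected spin psc manifold with $\pi_1M=\Gamma$ and $\dim M\ge \max(n_0(d,b),7)+7k-1$. Then, for some psc metric $g$, the index difference*
$$\pi_k(\mathcal R^+(M),g)\to KO_{\dim M+k+1}(C_r^*\Gamma)$$
*is onto.*

Our dimension bound is larger than that of [XYZ], which remains the better one rationally. Some dependence on the torsion is unavoidable, already in homological degree $0$.

**Proposition D.** *Fix $n=4k\ge4$ and a prime $p$, and let $G=(\mathbb Z/p)^r$. The exponent of the cokernel of $\kappa\colon R\Omega_n^G\to KO_n^G(\mathrm{pt})$ tends to infinity with $r$.*

### Method

Equivariant K-homology classes are represented by *twisted* Dirac operators [BHS]. The difficulty is to remove the twisting bundle. Without a group action one can use the first symplectic cobordism Pontryagin class, following Conner and Floyd [CF]. Geometrically this class is a degeneracy locus, so it needs transversality, which generally fails equivariantly.

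We isolate a condition on tangent representations that can always be arranged (§3) and under which the required transversality holds (§4). This gives a geometric equivariant Conner–Floyd splitting (§5). In §6 we construct a psc metric near the non-free locus. Inducing such a metric from a hypersurface is an idea of Gromov–Lawson, Carr [Ca] and Gajer [Ga].

## 2. Conventions and quoted results

A *$\Gamma$-manifold* is a smooth manifold with a smooth, proper, cocompact action. It has no boundary unless stated otherwise. Bundles, spin structures, maps and retractions are equivariant. The symbol $\mathbb R^a$ denotes a trivial representation or bundle.

An action on a manifold $Z$ is *$c$-free* if, for each $\gamma\neq1$, every component of $Z^\gamma$ has codimension at least $c$. Let $\Omega_n^{\Gamma,c}(X)$ be the bordism group of $c$-free spin $\Gamma$-manifolds over $X$, with $c$-free bordisms. The Dirac class $[Z]$ defines
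$$\beta\colon \Omega_n^{\Gamma,c}(X)\to KO_n^\Gamma(X),\qquad (Z,f)\mapsto f_*[Z].$$
We identify degrees in $KO$-theory modulo $8$. We use the following known results.

**(LO)** A finite-dimensional proper $\Gamma$-CW complex with stabilizers of bounded order carries a vector bundle $V$ such that each fibre $V_x$ is a nonzero multiple of $\mathbb R[\Gamma_x]$ [LO1, Corollary 2.8]. We call such a bundle *regular*.

**(E)** Let $L$ be a compact Lie group. A separable metrizable finite-dimensional $L$-space with finitely many orbit types embeds in a finite-dimensional representation [Mo]. A finite $L$-CW complex $Y$ embedded in a representation $U$ is a neighbourhood retract [Ja]. Shrink the neighbourhood to a compact smooth domain and double it, as in [BOSW]. This shows that $Y$ is a retract of a closed $L$-manifold $D$ with $TD\oplus\mathbb R\cong D\times(U\oplus\mathbb R)$.

**(K1)** For a $\Gamma$-manifold $N$, the group $KO^0_\Gamma(N)$ is the Grothendieck group of finite-dimensional real vector bundles [LO2], which may be taken smooth. It agrees with $KO_0(C_0(N)\rtimes\Gamma)$. Indeed, this crossed product is Morita equivalent to the unital algebra of equivariant endomorphisms of a regular bundle; compare [BHS, §6]. Quaternionic bundles define classes in $KO^4_\Gamma(N)$.

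**(K2)** For a spin $\Gamma$-manifold $N$ of dimension $n$, cap product with $[N]$ is an isomorphism $KO_\Gamma^j(N)\to KO^\Gamma_{n-j}(N)$ [Ka, §4].

**(K3)** Let $i\colon Z\to Q$ be an embedding of spin $\Gamma$-manifolds of codimension divisible by $4$. Then $i_*(a\cap[Z])=i_!(a)\cap[Q]$, where $i_!$ is the Thom isomorphism followed by extension by zero. In particular, if $Z$ is the transverse zero set of a section of a spin bundle $\mathcal N$, then $i_*[Z]=e(\mathcal N)\cap[Q]$, where $e$ is the $KO$-Euler class.

Quaternionic bundles, in particular bundles of the form $B^{\oplus4}=B\otimes\mathbb H$, have canonical spin structures, because $Sp(r)$ is simply connected.

## 3. Saturated thickenings

Call a real representation $T$ of a finite group $H$ *saturated* if it contains $\mathbb R[H]^{\oplus t}$, where $t=\dim T^H$. If $T\oplus\mathbb R$ is saturated, so is $T$. Moreover,
$$T\oplus\mathbb R^a\cong T'\oplus\mathbb R[H]^{\oplus s}\ \text{ with }\ \dim T'\le a\quad\Longrightarrow\quad T\text{ is saturated}. \tag{2}$$
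Indeed, in this case $\dim T^H\le s$, and every nontrivial irreducible occurs in $T$ at least as often as in $\mathbb R[H]^{\oplus s}$.

**Lemma 3.1.** *For all $d,b,c$ there is $n_1(d,b,c)$ such that, for $n\ge n_1$, every finite $\Gamma$-complex $X$ of type $(d,b)$ is a retract of a spin $\Gamma$-manifold $N$ with these properties:*

* *$\dim N\le n$ and $\dim N\equiv n \pmod 8$;*
* *$N$ is $c$-free;*
* *$T_xN\oplus\mathbb R^5$ is a saturated representation of $\Gamma_x$ for every $x\in N$.*

*If $\Gamma$ has a torsion-free normal subgroup of index $m$ and $c\le14$, then $n\ge2m(d+8)$ suffices.*

*Proof. Step 1.* We claim that $X$ has a regular bundle of constant rank at most $v$ and is a retract of a $\Gamma$-manifold $N_1$ of dimension at most $\nu$, where $v$ and $\nu$ depend only on $(d,b)$. It suffices to find common bounds for any given sequence $(\Gamma_i,X_i)$ of type $(d,b)$.

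Put $\Gamma_\infty=\bigoplus_i\Gamma_i$. Make the complex $\coprod_i\Gamma_\infty\times_{\Gamma_i}X_i$ connected by attaching free $1$-cells, and apply (LO). This gives regular bundles on all the $X_i$, of one rank $v$.

Let $\mathcal F_i\to X_i$ be the orthonormal frame bundle for an invariant metric. The group $\Gamma_i$ acts freely on $\mathcal F_i$. The quotient $Y_i=\mathcal F_i/\Gamma_i$ is a finite $O(v)$-CW complex of dimension at most $d+\dim O(v)$, with stabilizers of order at most $b$. There are finitely many conjugacy classes of such subgroups in $O(v)$, so $\coprod_iY_i$ embeds in one representation. Let $\nu$ be its dimension.

By (E), $Y_i$ is a retract of a closed $O(v)$-manifold $D_i$ of dimension $\nu$. The covering $D_i\times_{Y_i}\mathcal F_i$ of $D_i$ has commuting actions of $\Gamma_i$ and $O(v)$, and the latter is free. Its quotient by $O(v)$ is a $\Gamma_i$-manifold that retracts onto $X_i$. This proves the claim.

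*Step 2.* Let $V$ and $N_1$ be as in Step 1. Fix $k$ with $4k\ge d+4\nu+12$ and $2k\ge c$, and let $4\nu+5\le a\le4\nu+12$.

The fixed subspaces of the fibres of $V^{\oplus4k}$ have dimension at least $a+d$. Their Stiefel manifolds of $a$-frames are therefore $(d-1)$-connected. Induction over the cells of $X$ gives a splitting $V^{\oplus4k}\cong V'\oplus\mathbb R^a$. Pull these bundles back to $N_1$, and define the sphere bundle
$$N=S\big((TN_1)^{\oplus3}\oplus V'\oplus\mathbb R\big)\longrightarrow N_1 .$$
It has a section, so $N$ retracts onto $X$. Omitting pullbacks,
$$TN\oplus\mathbb R^{a+1}\cong (TN_1)^{\oplus4}\oplus V^{\oplus4k}\oplus\mathbb R .$$
Thus $N$ is spin, and (2) shows that $T_xN\oplus\mathbb R^5$ is saturated. A nontrivial element fixes at most half of a regular representation, so $N$ is $2k$-free. The eight values of $a$ give all residues of $\dim N$ modulo $8$, and $\dim N\le4\nu+4kv=:n_1$.

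*Step 3: the explicit bound.* Let $\Gamma_0$ be the given subgroup, $G=\Gamma/\Gamma_0$ and $Y=X/\Gamma_0$. Choose a nonequivariant embedding $e\colon Y\to\mathbb R^{2d+1}$. Then $y\mapsto(e(g^{-1}y))_{g\in G}$ embeds $Y$ equivariantly in $\mathbb R[G]^{\oplus(2d+1)}$.

Choose $s\in\{2d+14,2d+16\}$ divisible by $4$, and choose $5\le a\le12$ with $sm-a\equiv n \pmod 8$. Write $\mathbb R[G]^{\oplus s}=U\oplus\mathbb R^a$. Then $Y$ embeds in $U$. Take $D$ from (E) and put $N=D\times_YX$.

This is a spin $\Gamma$-manifold of dimension $sm-a\le 2m(d+8)$ that retracts onto $X$. Its stabilizers inject into $G$, and $T_xN\oplus\mathbb R^a\cong\mathbb R[G]^{\oplus s}$. Saturation follows from (2). The action is free if $m=1$. If $m\ge2$, its fixed sets have codimension at least $sm/2\ge14$. ∎

## 4. Equivariant transversality

In §§4–5, Hom and End of quaternionic spaces mean the real vector spaces of $\mathbb H$-linear maps.

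Let $\phi\colon F\to E$ be a smooth homomorphism of quaternionic bundles over a manifold $P$. Differentiating in local trivializations gives a well-defined map
$$D_x\phi\colon T_xP\to\operatorname{Hom}(\ker\phi_x,\operatorname{coker}\phi_x).$$
Call $\phi$ *generic at $x$* if this map is onto, and *generic* if it is generic at every point.

**Lemma 4.1.** *Let $\Gamma$ act smoothly and properly on $P$, with every $T_xP$ saturated. Let $E,F$ be quaternionic $\Gamma$-bundles with $E_x\cong F_x$ as $\Gamma_x$-representations for all $x$. Let $\phi_0\colon F\to E$ be equivariant and generic at all points of a closed invariant set $C$, possibly empty. Then there is a generic equivariant $\phi$ that agrees with $\phi_0$ on $C$.*

*Proof. Step 1: a codimension estimate.* Let $T$ be a saturated representation of a finite group $H$, put $t=\dim T^H$, and let $F_0$ be a quaternionic representation of $H$. The space of invariant $1$-jets is
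$$J=\operatorname{End}(F_0)^H\oplus\operatorname{Hom}_{\mathbb R}(T,\operatorname{End}F_0)^H .$$
Let $B\subset J$ consist of the pairs $(A,L)$ for which the induced map $T\to\operatorname{Hom}(\ker A,\operatorname{coker}A)$ is not onto. Equivalently, the map
$$T\oplus\operatorname{End}F_0\oplus\operatorname{End}F_0\to\operatorname{End}F_0,\qquad (w,S,S')\mapsto Lw+SA+AS'$$
is not onto. So $B$ is a closed real algebraic set. We claim that
$$\operatorname{codim}_JB>t. \tag{3}$$

The algebra $\operatorname{End}(F_0)^H$ is a product of matrix algebras over $\mathbb R$, $\mathbb C$ and $\mathbb H$. Stratify it by the ranks in these factors. On a stratum, $\ker A$ and $\operatorname{coker}A$ are both isomorphic to a fixed representation $K$, and the stratum has codimension
$$e=\dim\operatorname{End}(K)^H .$$
Strata with $e>t$ already satisfy the estimate. So assume $e\le t$, and fix $A$ in the stratum.

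The complexification of $\operatorname{End}K$ is $\operatorname{End}_{\mathbb C}K$. Hence the character of $\operatorname{End}K$ is $|\chi_K|^2\geq0$, where $\chi_K$ is the complex character of $K$.

Let $W$ be an irreducible real representation, with endomorphism algebra $\mathbb D$ of real dimension $\delta$. Let $m_T$ and $m_K$ be its multiplicities in $T$ and in $\operatorname{End}K$. Then
$$\delta m_K=\frac1{|H|}\sum_{h\in H}\chi_W(h)|\chi_K(h)|^2\le \frac{\dim W}{|H|}\sum_{h\in H}|\chi_K(h)|^2=e\dim W .$$
Saturation gives $\delta m_T\ge t\dim W$. In particular $m_T\geq m_K$.

The $W$-isotypic part of an equivariant map $T\to\operatorname{End}K$ is an $m_K\times m_T$ matrix over $\mathbb D$. If $m_K=0$, it is always onto. Otherwise the non-surjective matrices have real codimension
$$\delta(m_T-m_K+1)\ge(t-e)\dim W+1\ge t-e+1 .$$
Passing from $L$ to the induced equivariant map $T\to\operatorname{End}K$ is a linear surjection, because taking invariants is exact. So the part of $B$ over our stratum has codimension at least $e+(t-e+1)$. This proves (3).

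*Step 2: perturbation.* Let $\mathcal X$ be the Fréchet space of smooth equivariant homomorphisms $F\to E$ that vanish to infinite order on $C$. For $\psi\in\mathcal X$, the map $\phi_0+\psi$ is generic on $C$.

Let $x\notin C$, $H=\Gamma_x$ and $T=T_xP$. Identify a slice at $x$ with a ball in $T$. Over it, trivialize $E$ and $F$ equivariantly with the same fibre $F_0$. At points of $T^H$, jets of equivariant homomorphisms lie in $J$.

Every element of $J$ is the jet at $x$ of an element of $\mathcal X$: multiply the corresponding affine map by an invariant cutoff and extend by translation. Hence there are a finite-dimensional subspace $\mathcal S\subset\mathcal X$ and a compact ball $O\subset T^H$ about $x$ such that the jets of $\mathcal S$ span $J$ at all points of $T^H$ near $O$.

For any $\psi\in\mathcal X$, the map $(y,\sigma)\mapsto j^1_y(\phi_0+\psi+\sigma)\in J$ is therefore a submersion near $O\times\mathcal S$ in $T^H\times\mathcal S$. By (3), the preimage of $B$ is a finite union of submanifolds of dimension less than $\dim\mathcal S$. Its projection to $\mathcal S$ has measure zero. So the set of $\psi$ for which $\phi_0+\psi$ is generic on $O$ is dense in $\mathcal X$. It is open because $B$ is closed and $O$ is compact.

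Since $\Gamma$ has countably many finite subgroups, countably many such sets $O$ cover $P\setminus C$. Baire's theorem finishes the proof. ∎

## 5. Removing the twisting bundle

Let $\ell$ and $B$ be quaternionic bundles of ranks $1$ and $r$. The real bundle $\operatorname{Hom}(\ell,B)$ is associated with the representation $(\mathbb R^4)^r$ of the simply connected group $Sp(1)\times Sp(r)$. An orientation of $\mathbb R^4$ thus gives it a spin structure, natural in $\ell$ and $B$ and compatible with direct sums in $B$.

For $r=1$ this is the standard representation of $Spin(4)=Sp(1)\times Sp(1)$, and the half-spin representations are the two quaternionic lines. We orient $\mathbb R^4$ so that
$$e(\operatorname{Hom}(\ell,\ell'))=[\ell]-[\ell']\in KO^4 . \tag{4}$$

Now let $P$ be a spin manifold with a proper spin action of $\Gamma$. Let $E,F$ be quaternionic $\Gamma$-bundles of rank $r\geq1$ with $E_x\cong F_x$ for all $x$, and let $\phi\colon F\to E$ be generic and equivariant. Let $\pi\colon Q\to P$ be the bundle of quaternionic lines in $F$, with tautological line bundle $\ell$. Its vertical tangent bundle is $\operatorname{Hom}(\ell,\pi^*F/\ell)$, so $Q$ is spin. Put
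$$Z(\phi)=\{(x,\ell)\in Q:\ \phi_x(\ell)=0\}.$$

**Lemma 5.1.**

1. *$Z(\phi)$ is an invariant spin submanifold of dimension $\dim P-4$.*
2. *If $P$ is $(c+2)$-free, then $Z(\phi)$ is $c$-free.*
3. *If $P$ is cocompact, then $\pi_*[Z(\phi)]=([F]-[E])\cap[P]$.*

*Proof.* (1) The set $Z(\phi)$ is the zero set of the section $\phi|_\ell$ of the spin bundle $\mathcal N=\operatorname{Hom}(\ell,\pi^*E)$. At a zero, the vertical derivative has image $\operatorname{Hom}(\ell,\operatorname{im}\phi_x)$. Modulo this image, the derivative is $D_x\phi$ followed by restriction to $\ell$. This maps onto $\operatorname{Hom}(\ell,\operatorname{coker}\phi_x)$, so the section is transverse to zero. The dimension is $\dim P+4(r-1)-4r$.

(2) Let $z=(x,\ell)\in Z(\phi)$. As representations of $\Gamma_z$,
$$T_zZ(\phi)\oplus\operatorname{Hom}(\ell,E_x)\cong T_xP\oplus\operatorname{Hom}(\ell,F_x/\ell).$$
Since $E_x\cong \ell\oplus F_x/\ell$, we get $T_zZ(\phi)\oplus\operatorname{End}(\ell)\cong T_xP$. An element of $\Gamma_z$ acts on $\operatorname{End}(\ell)\cong\mathbb H$ by conjugation, and so fixes at least a $2$-plane. Thus codimensions of fixed sets drop by at most $2$.

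(3) By (K3), we must compute $\pi_*(e(\mathcal N)\cap[Q])$. Let $L=Sp(r)\times Sp(r)$, with standard representations $F_0$ and $E_0$. The frames of $F$ and $E$ form a $\Gamma$-equivariant principal $L$-bundle $\mathcal P\to P$. Then $Q=\mathcal P\times_LQ_0$, where $Q_0=\mathbb HP(F_0)$, and $e(\mathcal N)$ is associated with
$$a=e(\operatorname{Hom}(\ell,E_0))\in KO_L^{4r}(Q_0).$$

Embed $Q_0$ in a representation $U$ of $L$ of dimension divisible by $8$. It is a spin representation because $L$ is simply connected. Let $j\colon Q_0\to S^U$ be the embedding and $o\colon \mathrm{pt}\to S^U$ the origin. The topological index $\operatorname{ind}a\in KO_L^4(\mathrm{pt})$ satisfies $j_!a=o_!(\operatorname{ind}a)$ by definition. Pass to associated bundles, apply (K3) to the embeddings of $Q$ and $P$ in $\mathcal P\times_LS^U$, and project to $P$. This gives
$$\pi_*(e(\mathcal N)\cap[Q])=(\mathcal P\times_L\operatorname{ind}a)\cap[P].$$

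The group $KO_L^4(\mathrm{pt})$ is the Grothendieck group of quaternionic representations of $L$. So $\operatorname{ind}a$ is determined by its complex character on the maximal torus. Over this torus, $F_0$ and $E_0$ split into quaternionic lines, with characters $f_1,\dots,f_r$ and $e_1,\dots,e_r$. The fixed points in $Q_0$ are the $r$ coordinate lines. The localization formula [AS] and (4) give
$$\operatorname{ind}a=\sum_{j=1}^r\frac{\prod_i(f_j-e_i)}{\prod_{i\ne j}(f_j-f_i)} .$$
This is the sum of the residues of $\prod_i(z-e_i)/\prod_i(z-f_i)$. It therefore equals the coefficient of $z^{-1}$ in the expansion at infinity, which is $\sum f_i-\sum e_i$. Hence $\operatorname{ind}a=[F_0]-[E_0]$. ∎

**Theorem 5.2.** *Let $X$ be a finite $\Gamma$-complex of type $(d,b)$ and let $n\ge n_1(d,b,c+2)$. Then*
$$\beta\colon\Omega_n^{\Gamma,c}(X)\to KO_n^\Gamma(X)$$
*is split surjective. If $\Gamma$ has a torsion-free normal subgroup of index $m$ and $c\le12$, then $n\ge2m(d+8)$ suffices.*

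*Proof.* Take a $(c+2)$-free manifold $N$ from Lemma 3.1. Since $X$ is a retract of $N$, it suffices to treat $X=N$. Since we may multiply by copies of $\mathrm{Bt}$, we may assume $n=\dim N$. By (K1) and (K2), it is then enough to assign to each real bundle $A$ on $N$ a class $\zeta(A)\in\Omega_n^{\Gamma,c}(N)$, additive in $A$, with $\beta\zeta(A)=[A]\cap[N]$.

Let $\lambda$ be the Hopf line bundle on $S^4=\mathbb HP^1$. The class $[\lambda]-[\mathbb H]$ generates $\widetilde{KO}{}^4(S^4)$. Orient $S^4$ so that this class is dual to a point. On $P=N\times S^4$ put
$$F=A\boxtimes\lambda,\qquad E=A\boxtimes\mathbb H .$$
These bundles have isomorphic fibre representations, so Lemma 4.1 gives a generic $\phi\colon F\to E$. Define $\zeta(A)=[Z(\phi)\to N]$. If the rank of $A$ varies, do this separately where it is constant, taking the empty manifold where it is zero. By Lemma 5.1 and (K3), $Z(\phi)$ is a $c$-free spin $n$-manifold with $\beta\zeta(A)=[A]\cap[N]$.

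*Independence of $\phi$.* The tangent representations of $P\times\mathbb R$ are saturated. Given generic $\phi_0$ and $\phi_1$, Lemma 4.1 gives a generic homomorphism over $P\times\mathbb R$ equal to $\phi_0$ for $t\le1/3$ and to $\phi_1$ for $t\ge2/3$. Its locus over $P\times[0,1]$ is a $c$-free spin bordism from $Z(\phi_0)$ to $Z(\phi_1)$.

*Additivity.* The bundle $\lambda$ is trivial on each closed hemisphere $D_\pm$. Given $A_1$ and $A_2$, use Lemma 4.1 to choose generic maps $\phi_1$ and $\phi_2$ that are invertible over $N\times D_+$ and $N\times D_-$, respectively. At every point one of them is invertible. Hence $\phi_1\oplus\phi_2$ is generic and
$$Z(\phi_1\oplus\phi_2)=Z(\phi_1)\sqcup Z(\phi_2).$$
Along $Z(\phi_1)$, the bundles $TQ$ and $\mathcal N$ acquire the extra summands $\operatorname{Hom}(\ell,F_2)$ and $\operatorname{Hom}(\ell,E_2)$. The map $\phi_2$ identifies these as spin bundles, so the induced spin structure is unchanged. The same holds along $Z(\phi_2)$. ∎

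## 6. Positive scalar curvature near the non-free locus

**Proposition 6.1.** *Let $Z$ be a $10$-free $\Gamma$-manifold with an invariant Riemannian metric, and let $\Sigma=\bigcup_{\gamma\ne1}Z^\gamma$. Then $\Sigma$ has arbitrarily small invariant closed neighbourhoods $W_+$, with smooth boundary, that carry an invariant psc metric which is a product near $\partial W_+$.*

*The same holds if $Z$ has boundary and its metric is a product near $\partial Z$. In that case $W_+$ and its psc metric are products near $\partial Z$, and their restrictions to $\partial Z$ are preserved by every equivariant isometry of $\partial Z$.*

*Proof.* Assume first that $\partial Z=\emptyset$. We may assume $\Sigma\neq\emptyset$. We realize $W_+$ as part of a level set in the Riemannian product $Z\times\mathbb R$.

For a symmetric bilinear form $A$, put
$$\theta(A)=\operatorname{tr}A-2|A|,$$
where $|A|$ is the Hilbert–Schmidt norm. The function $\theta$ is superadditive and positively homogeneous. If $A'$ is the restriction of $A$ to a hyperplane, then $\operatorname{tr}A'-|A'|\ge\theta(A)$. Consequently
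$$\theta(A)\ge0\quad\Longrightarrow\quad(\operatorname{tr}A')^2-|A'|^2\ge\theta(A)^2. \tag{5}$$

*Step 1: one fixed set.* Let $h\colon\mathbb R\to[0,\infty)$ be the smooth function that vanishes for $t\le0$ and has $h''(t)=e^{-1/t}$ for $t>0$. Then $(h')^2\le 2h$. For $\gamma\ne1$ put
$$q_\gamma(x,t)=\operatorname{dist}(x,Z^\gamma)^2+h(t).$$
The submanifolds $Z^\gamma$ form a locally finite family permuted by $\Gamma$. By cocompactness, all estimates below are uniform in $x$ and $\gamma$.

Where $q_\gamma$ is small, it is smooth and $|dq_\gamma|^2\le4q_\gamma$. Also $\operatorname{Hess}q_\gamma=2\Pi+o(1)$ as $q_\gamma\to0$, where $\Pi$ is an orthogonal projection of rank $k\ge10$. With $w=dq_\gamma/\sqrt{q_\gamma}$ we have $|w|^2\le4$ and
$$q_\gamma\operatorname{Hess}\log q_\gamma=2\Pi-w\otimes w+o(1).$$
The form $2\Pi-w\otimes w$ has trace at least $2k-4$ and squared norm at most $4k+16$. For $k\ge10$ we have $2k-4-4\sqrt{k+4}>1$. So there is $\delta>0$ such that
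$$\theta(\operatorname{Hess}\log q_\gamma)\ge\frac1{2q_\gamma}\qquad\text{whenever }0<q_\gamma\le\delta. \tag{6}$$

*Step 2: all fixed sets.* Choose a smooth nondecreasing function $\psi$ on $(0,\infty)$ with $\psi(s)=\log(s/\delta)$ for $s\le\delta/2$ and $\psi(s)=0$ for $s\ge\delta$. Put
$$u=\sum_{\gamma\ne1}\psi(q_\gamma),\qquad q=\min_{\gamma\ne1}q_\gamma,$$
with $u=-\infty$ where $q=0$. The number of nonzero terms at a point is uniformly bounded. Hence $u\to-\infty$ if and only if $q\to0$, uniformly. Terms with $q_\gamma\ge\delta/2$ have bounded first and second derivatives. By (6) and superadditivity, there is a constant $C$ such that, for $0<q\le\delta/2$,
$$\theta(\operatorname{Hess}u)\ge\frac1{2q}-C,\qquad |du|^2\le\frac Cq . \tag{7}$$

Let $-\Lambda$ be a very negative regular value of $u_0=u(\cdot,0)$. Put $M=u_0^{-1}(-\Lambda)$ and $Y=u^{-1}(-\Lambda)$. On $Y\cap\{t>0\}$ we have $\partial_tu>0$, and
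$$Y\cap\{t\le0\}=M\times(-\infty,0].$$
So $Y$ is a smooth invariant hypersurface, and its induced metric is a product for $t\le0$. Its second fundamental form is $\pm\operatorname{Hess}u|_{TY}/|du|$. The curvature of $Z$ is bounded, so the Gauss equation, (5) and (7) give
$$\operatorname{scal}_Y\ge\frac qC\Big(\frac1{2q}-C\Big)^2-C'$$
for a constant $C'$. This is positive when $\Lambda$ is large.

*Step 3: identification with a neighbourhood.* For fixed $x$, the function $t\mapsto u(x,t)$ is nondecreasing from $u_0(x)$ to $0$. It has positive derivative wherever it equals $-\Lambda$ and $t>0$. Hence projection maps $Y\cap\{t>0\}$ diffeomorphically onto $\{u_0<-\Lambda\}$.

Use the normalized gradient flow of $u_0$ to get coordinates $(y,s)$ near $M$, with $s=u_0+\Lambda$. For small $\tau>0$, the part of $Y$ with $t\le\tau$ is a graph $s=-\sigma(y,t)$. Here $\sigma=0$ for $t\le0$, and $\partial_t\sigma>0$ for $t>0$.

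Choose a small smooth function $\chi\geq0$ with $\chi'<0$ on $[-1,\tau/2)$ and $\chi=0$ on $[\tau/2,\infty)$. For $-1\leq t\le\tau$, replace the projection by
$$(y,t)\mapsto(y,\chi(t)-\sigma(y,t)).$$
The second coordinate has strictly negative $t$-derivative. We obtain an equivariant diffeomorphism from $Y\cap\{t\ge-1\}$ onto $W_+=\{u_0\le-\Lambda+\chi(-1)\}$. Transport the metric along it. As $\Lambda\to\infty$, the sets $W_+$ shrink to $\Sigma$.

If $Z$ has boundary, attach a half-infinite cylinder and take $\sqrt\delta$ smaller than half the collar width. The estimates remain uniform, and the whole construction is independent of the collar coordinate near $\partial Z$. On $\partial Z$ it depends only on the Riemannian $\Gamma$-manifold $\partial Z$ and on $h,\psi,\Lambda,\tau,\chi$. This proves the last assertion. ∎

## 7. Proofs of Theorem A and Corollary B

**Proof of Theorem A.** Put $n_0(d,b)=n_1(d,b,12)$. Under either dimension hypothesis, Theorem 5.2 gives a splitting
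$$\sigma\colon KO_n^\Gamma(X)\to\Omega_n^{\Gamma,10}(X)$$
of $\beta$. The group $KO_n^\Gamma(X)$ is finitely generated, by induction over the cells. Write it as a direct sum of cyclic groups. It suffices to define the lift on each summand.

Let $x$ generate a summand, and let $Z$ represent $\sigma(x)$. Apply Proposition 6.1 and put $W_-=Z\setminus\operatorname{int}W_+$. The action on $W_-$ is free. So we get a class $w\in R\Omega_n^\Gamma$, and $\kappa(w)$ is the image of $x$. If $x$ has infinite order, send $x$ to $w$.

If $x$ has finite order $k$, then $k$ copies of $Z$ bound a $10$-free spin $\Gamma$-manifold $T$. Give $T$ an invariant metric that is a product near the boundary and is the same on all $k$ copies. Apply Proposition 6.1 to $T$ instead. It induces the same cycle $w$ on each copy of $Z$, and it makes $T$ a null-bordism of $kw$ in $R\Omega_n^\Gamma$. Send $x$ to this $w$. ∎

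**Proof of Corollary B.** Part 1 follows from Theorem A and (1), since each class comes from a finite subcomplex. For part 3 take $X=\underline E\Gamma$. Then $\mu^{-1}$, followed by the lift and by $\mathrm{res}$, splits $\alpha$. For finite $\Gamma$ take $X=\mathrm{pt}$, $d=0$ and $m=|\Gamma|$.

For part 2 we use the map from Stolz' exact sequence to the analytic exact sequence
$$KO_n^\Gamma(E)\to KO_n(C_r^*\Gamma)\xrightarrow{\ \partial\ }S_{n-1}^\Gamma(E)\to KO_{n-1}^\Gamma(E)\to KO_{n-1}(C_r^*\Gamma).$$
This map is natural in the proper $\Gamma$-space $E$ and satisfies $\rho\partial=\partial\alpha$; see [XYZ, Proposition 2.2].

Let $\iota\colon E\Gamma\subset\underline E\Gamma$. Suppose that $s\in S_{n-1}^\Gamma(E\Gamma)$ satisfies $\iota_*s=0$, and let $y\in KO_{n-1}^\Gamma(E\Gamma)$ be its image. Then $\iota_*y=0$. So there are finite subcomplexes $A\subset E\Gamma$ and $A\subset B\subset\underline E\Gamma$ such that $y$ comes from a class $y_A$ on $A$ that vanishes on $B$. Form the double mapping cylinder
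$$X=B\cup(A\times[-1,1])\cup B .$$
Then $y_A$ is the Mayer–Vietoris boundary of some $x\in KO_n^\Gamma(X)$. By Theorem 5.2, $x=f_*[Z]$ for a $10$-free spin $\Gamma$-manifold $Z$ with $\dim Z\equiv n\pmod 8$.

Cut $Z=Z'\cup_MZ''$ along an invariant hypersurface $M\subset f^{-1}(A\times(-1,1))$ that separates the preimages of the two copies of $B$. A regular level set of a smooth invariant function will do. The Mayer–Vietoris boundary of $[Z]$ is $\pm[M]$, so $M$ represents $\pm y$.

The action near $M$ is free, so we can choose $W_+$ in Proposition 6.1 disjoint from $M$. Put $W'=W_+\cap Z'$. Then $Z'\setminus\operatorname{int}W'$ is a free bordism between $M$ and the psc manifold $\partial W'$. With the appropriate orientation, $\partial W'$ defines a class $v\in \mathrm{Pos}_{n-1}(B\Gamma)[\mathrm{Bt}^{-1}]$ with Dirac class $y$. It bounds the proper psc manifold $W'$, so $\iota_*\rho(v)=0$.

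By exactness, $s-\rho(v)=\partial z$ for some $z\in KO_n(C_r^*\Gamma)$. Since $\iota_*\partial z=0$, the class $z$ lies in the image of $\mu$. By part 1, $z=\alpha(w)$ for a stable class $w$. Thus $s=\rho(v+\partial w)$. Finally, if $\mu$ is an isomorphism, then $S_*^\Gamma(\underline E\Gamma)=0$. ∎

## 8. Proof of Corollary C

To define the index difference of an $S^k$-family of psc metrics, extend it to a family of metrics over $D^{k+1}$. The Dirac operators twisted by the Mishchenko bundle are invertible over $S^k$, and one takes their family index [ERW]. We use two known facts.

* For $k=0$ this agrees, up to sign, with the relative higher index. This is the spectral flow theorem [Bu].
* A spin surgery over $B\Gamma$ of codimension at least $3$ induces a map between the spaces of psc metrics that preserves index differences. This follows from the parametrized surgery theorem of Chernysh and Walsh (see [EF]) and the additivity theorem for the index in [ERW].

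Put $n=\dim M+1-7k$. By Theorem A and (1), $\alpha\colon R_n(B\Gamma)\to KO_n(C_r^*\Gamma)$ is onto. Let $M_0$ be the product of $S^{n-5}$ with a closed spin $4$-manifold with fundamental group $\Gamma$, and fix a psc metric $g_0(0)$ on it.

Let $z\in KO_n(C_r^*\Gamma)$. Since $R_n(B\Gamma)\cong P(M_0)$, there is a path of metrics $g_0(t)$, $0\le t\le1$, starting at $g_0(0)$, with psc endpoints and index difference $z$. Likewise, since $\mathrm{Bt}$ defines a class in $R_8(\mathrm{pt})$, there are paths $g_1(t),\dots,g_k(t)$ on $S^7$ with psc endpoints whose index difference is the Bott element.

Rescale each path by a positive function of $t$, so that its scalar curvature is at least $-1$ for all $t$ and greater than $k$ at $t=0,1$. The product metrics
$$g_0(t_0)\oplus\dots\oplus g_k(t_k)\qquad\text{on}\qquad M_1=M_0\times(S^7)^k$$
are then psc for $(t_0,\dots,t_k)\in\partial[0,1]^{k+1}\cong S^k$. Their family of Dirac operators is the exterior product of the $k+1$ given families. Its index is therefore $\pm z$ times the $k$-th power of the Bott element. As $z$ varies, all these spheres lie in one path component of $\mathcal R^+(M_1)$. So the conclusion holds for $M_1$.

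The manifold $M_1$ is spin null-bordant over $B\Gamma$, so $M\sqcup M_1$ is bordant to $M$. The map $M\to BSpin\times B\Gamma$ is $2$-connected. By the usual handle argument [RS], $M$ is obtained from $M\sqcup M_1$ by spin surgeries over $B\Gamma$ of codimension at least $3$. Fix a psc metric on the component $M$. The second fact then gives a map $\mathcal R^+(M_1)\to\mathcal R^+(M)$ that preserves index differences. ∎

## 9. Proof of Proposition D

Let $Z=W_-\cup W_+$ be a cycle for $R\Omega_n^G$. Choose an integer $C>0$, depending only on $n$, such that $C\hat A_k$ is an integral polynomial in the Pontryagin classes. We show that
$$p^r\ \text{ divides }\ p^nC\,\hat A(Z). \tag{8}$$

A component of $Z$ that is fixed pointwise by a nontrivial element lies in $W_+$. It is psc, so its $\hat A$-genus vanishes. Discard all such components. Then $G$ acts freely on a dense open set and preserves the orientation. It therefore permutes freely the top simplices of a sufficiently subdivided invariant triangulation. Hence the image of the fundamental class of $Z$ in $H_n(Z/G;\mathbb Z)$ is divisible by $p^r$.

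Consider the Leray spectral sequence of $EG\times_GZ\to Z/G$. Its coefficient sheaves have stalks $H^j(G_x;\mathbb Z)$. For $j>0$ these are killed by $p$, since $G_x$ is elementary abelian. So $p^n$ kills the cokernel of
$$H^n(Z/G;\mathbb Z)\to H^n(EG\times_GZ;\mathbb Z).$$
The Pontryagin classes of $Z$ extend to $EG\times_GZ$. Thus $p^nC\hat A_k(TZ)$ is pulled back from an integral class on $Z/G$, and (8) follows.

The generator of $KO_n(\mathrm{pt})$, with trivial $G$-action, has numerical index $1$ or $2$. By (8), its order in the cokernel of $\kappa$ is at least $p^{r-n}/(2C)$. ∎
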